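\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\def\Rset{{\mathbb R}}
\def\Zset{{\mathbb Z}}
\def\Cset{{\mathbb C}}
\def\Pset{{\mathbb P}}
\def\Eset{{\mathbb E}}
\def\Cscr{{\cal C}}
\def\Gr{{\rm Gr}}
\def\GL{{\rm GL}}
\def\qed{\ \vrule width.2cm height.2cm depth0cm\smallskip}

\begin{document}

\begin{center}
\Large Discrete concavity of Littlewood--Richardson coefficients\\
and Okounkov's conjecture
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\small {\bf Abstract.} A Littlewood--Richardson coefficient counts the
integer discrete concave functions (hives) with given boundary data.
Okounkov conjectured that this number is a log-concave function of the
data, and Chindris, Derksen and Weyman found a counterexample. We show
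that a large part of the conjecture is nevertheless true. The
coefficients are log-concave along every root direction, in all three
weights at once and with no restriction on the weights. On each
coordinate box inside the dominant chamber they form a Lorentzian
array.

For arbitrary directions, we prove the conjectured inequality for
$\GL_n$ up to a factor $M^{O(n)}$, where $M$ bounds the entries,
provided that consecutive entries differ by at least
$C\sqrt{M\log M}$. Some condition of this kind is necessary: without
it the inequality can fail by a factor $e^{\Omega(n^2)}$ with $M=n$.
\end{quote}

\noindent
{\em Keywords}: Littlewood--Richardson coefficient, Hive,
Gelfand--Tsetlin pattern, Log-concavity, Lorentzian polynomial

\section{Introduction}

Let $n\ge2$. A {\em triple} is a vector
$x=(\lambda,\mu,\nu)\in\Rset^{3n}$ made of three $n$-tuples. Its {\em
gaps} are the differences $\lambda_i-\lambda_{i+1}$, $\mu_i-\mu_{i+1}$,
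$\nu_i-\nu_{i+1}$, and the triples with nonnegative gaps form the {\em
chamber} $\Cscr$. For an integer triple in $\Cscr$ put
$$
c(x):=\dim\,(V_\lambda\otimes V_\mu\otimes V_\nu)^{\GL_n},
$$
where $V_\lambda$ is the irreducible module with highest weight
$\lambda$. For the other integer triples put $c(x):=0$. We write $|x|$
for the sum of the entries of a vector, $\|x\|$ for the largest
absolute value of an entry, and $e_p$ for the unit vectors. Clearly
$c(x)=0$ unless $|x|=0$. The Littlewood--Richardson coefficient
$c_{\lambda\mu}^\nu$ equals $c(\lambda,\mu,\nu^*)$, where
$\nu^*=(-\nu_n,\ldots,-\nu_1)$.

The number $c(x)$ counts the integer hives with boundary $x$~\cite{KT}.
The Kostka numbers, straight or skew, are special cases. Danilov,
Karzanov and Koshevoy~\cite{DKK} treated these as counts of
strip-concave arrays, described the boundary data for which they are
nonzero, and showed that both the count and the volume are symmetric in
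the content. For hives in general, the support of $c$ is the set of
integer points of a convex cone~\cite{Kly,KT}. The natural next
question is whether $c$ itself has a concavity property.

Okounkov~\cite{Ok} conjectured that $\log c$ is concave, in particular
that
\begin{equation}\label{eq:ok}
c(x)^2\ge c(x+d)\,c(x-d)
\end{equation}
for all integer $x,d$. For the volumes of hive polytopes this follows
from the Brunn--Minkowski inequality. For the numbers of integer points
it was refuted in~\cite{CDW}. Later Huh, Matherne, M\'esz\'aros and
St.~Dizier~\cite{HMMS} proved the special case in which $c$ is a Kostka
number and $d$ changes the content by a root. Our first result extends
this to all Littlewood--Richardson coefficients.

\begin{theorem}\label{t1}
Inequality~(\ref{eq:ok}) holds for every $x\in\Zset^{3n}$ and every
$d=e_p-e_q$, where $p,q\in\{1,\ldots,3n\}$.
\end{theorem}

In terms of $c_{\lambda\mu}^\nu$, these directions are of three kinds:
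moving a cell between two rows of one partition, moving a cell from
$\lambda$ to $\mu$, and adding a cell to $\nu$ together with a cell to
$\lambda$ or $\mu$. For example, with $\lambda=\mu=(2,1,0)$ the shapes
$\nu=(4,2,0),(3,2,1),(2,2,2)$ give the sequence $1,2,1$.

Theorem~\ref{t1} is the two-variable case of a stronger property. A set
$S\subset\Zset^s$ is {\em M-convex} if, for any $y,y'\in S$ and $p$
with $y_p>y'_p$, there is $q$ with $y_q<y'_q$ and $y-e_p+e_q\in S$. We
call a function $f:\Zset_+^s\to\Rset_+$ a {\em Lorentzian array} if its
support is M-convex (possibly empty) and, for each $m\in\Zset_+^s$, the
matrix
$$
\bigl(f(m+e_p+e_q)\bigr)_{p,q=1}^s
$$
has at most one positive eigenvalue. Equivalently, $\sum f(m)z^m/m!$ is
a Lorentzian polynomial in the sense of Br\"and\'en and
Huh~\cite{BH}.

For integer vectors $a\le b$, the {\em box} $[a,b]$ is the set of $x$
with $a\le x\le b$. It lies in $\Cscr$ exactly when each of the three
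parts of $b$ is obtained from the corresponding part of $a\in\Cscr$ by
adding a horizontal strip. We say that $c$ is {\em Lorentzian on}
$[a,b]$ if the array equal to $c(a+m)$ for $0\le m\le b-a$, and to zero
elsewhere, is Lorentzian.

\begin{theorem}\label{t2}
The function $c$ is Lorentzian on every box contained in $\Cscr$.
\end{theorem}

\begin{corollary}\label{cor}
Let $[a,b]\subset\Cscr$.

{\rm(i)} For distinct $p,q,r$, if the four points below lie in $[a,b]$,
then
$$
c(x+2e_p)\,c(x+e_q+e_r)\le 2\,c(x+e_p+e_q)\,c(x+e_p+e_r).
$$

{\rm(ii)} If an integer point $x$ is a convex combination
$\sum t_ix^i$ of integer points of $[a,b]$, then
$$
\prod_i c(x^i)^{t_i}\le c(x)\prod_{p:\,x_p>a_p}e\,(x_p-a_p+1).
$$
\end{corollary}

Part (i) says that, inside a box, $\log c$ obeys the rhombus
inequalities of a hive up to the additive constant $\log2$. Part (ii)
is an approximate form of the conjecture, valid as long as neighbouring
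entries move through ranges that do not overlap.

There is no M-convex function on the whole chamber to appeal to, since
the walls of $\Cscr$ destroy the exchange property. Still, the
information from different boxes can be combined. The next theorem
allows each entry to move by nearly the {\em square} of the gap.

\begin{theorem}\label{t3}
There is an absolute constant $C$ with the following property. Let
$M\ge2$ and $T\ge\log M$ be integers. Let $x^1,\ldots,x^\ell$ be integer
triples with $\|x^i\|\le M$ and $\|x^i-x^j\|\le T$, all of whose gaps are
at least $C\sqrt{T\log M}$. If a convex combination $x=\sum t_ix^i$ is
integer, then
$$
c(x)\ge M^{-Cn}\prod_i c(x^i)^{t_i}.
$$
\end{theorem}

Take $T=2M$ and consider the convex set of triples with entries in
$[-M,M]$ and gaps at least $C\sqrt{2M\log M}$. On this set $\log c$ is
within $Cn\log M$ of a concave function. The error should be compared
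with $\log c$ itself, which can have order $n^2\log M$. The estimate is
uniform up to the boundary of the support of $c$, where the hive
polytope is thin and its volume says little about its integer points.

The assumption on the gaps cannot simply be dropped. Since $c(0)=1$,
the following theorem concerns~(\ref{eq:ok}) with $d=x$.

\begin{theorem}\label{t4}
There is $\gamma>0$ such that for every large $n$ some integer triple
$x$ with $\|2x\|\le n$ satisfies
$c(2x)\ge e^{\gamma n^2}c(x)^2>0$.
\end{theorem}

So for general weights the conjecture fails at the leading order $n^2$.

\medskip\noindent
\underline{Remark~1}.
The results closest to ours are those of~\cite{HMMS}, where normalized
Schur polynomials are shown to be Lorentzian by intersecting a fixed
variety with hyperplanes. Coskun and Ross~\cite{CR} used the Hodge
index theorem to restrict the classes of irreducible subvarieties of
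Grassmannians, and our proof of Theorem~\ref{t2} is in the same spirit.
Approximate log-concavity of the numbers of contingency tables goes
back to Barvinok~\cite{Ba}. The capacity bound that we use is due to
Br\"and\'en, Leake and Pak~\cite{BLP}; Leake and Zhang~\cite{LZ} apply
capacity bounds to Kostka numbers. The example behind Theorem~\ref{t4}
exploits conjugation of partitions, as do the counterexamples
in~\cite{CDW}.

\medskip\noindent
\underline{Remark~2}.
Another concavity property of $c$ was found by Speyer~\cite{Sp}, who
proved the conjecture of Lam, Postnikov and Pylyavskyy; see
also~\cite{LN}. It compares two coefficients with the same $\nu$ and
the same sum $\lambda+\mu$, and it rests on L-convexity. Our results
concern the other basic notion of discrete convexity, M-convexity, and
do not use his.

\medskip
Theorems~\ref{t1} and~\ref{t2} are proved in Section~\ref{s2}, as
consequences of a statement about arbitrary irreducible varieties.
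Theorems~\ref{t3} and~\ref{t4} are proved in Sections~\ref{s3}
and~\ref{s4}. Section~\ref{s5} gives applications to skew Kostka
numbers and Gromov--Witten invariants and lists what remains open.

\section{Proof of Theorems~\ref{t1} and~\ref{t2}}\label{s2}

We use three known facts about Lorentzian arrays.

\begin{itemize}
\item[(L1)] Let $\eta,H_1,\ldots,H_s$ be nef divisor classes on an
irreducible projective variety, and fix $h\ge0$. Then
$m\mapsto\int\eta^hH_1^{m_1}\cdots H_s^{m_s}$ is a Lorentzian array
\cite[Theorems~2.10 and~4.6, Corollary~2.11]{BH}.

\item[(L2)] The coefficient arrays of two polynomials being Lorentzian,
so is that of their product~\cite[Corollary~3.8]{BH}. It is immediate
from the definition that multiplication by $e^{\langle w,m\rangle}$
preserves the property, and that the coefficient array of
$\sum_{i+j=k}z_0^iz_1^j$ has it.

\item[(L3)] If $f$ is a Lorentzian array supported on the hyperplane
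$|m|=k$, then every $m\in\Zset_+^s$ in this hyperplane satisfies
\cite[Theorem~5.10]{BLP}
$$
\inf_{w\in\Rset^s}\sum_{m'}f(m')\,e^{-\langle w,m'-m\rangle}
\le f(m)\prod_{p:\,m_p>0}e\,(m_p+1).
$$
\end{itemize}

Let $\Gr$ be the Grassmannian of $n$-dimensional subspaces of
$\Cset^N$. Let $F_j$ be the span of the first $j$ basis vectors. For a
partition $\kappa$ in the $n\times(N-n)$ rectangle, the Schubert variety
$$
X_\kappa:=\{V\in\Gr:\ \dim(V\cap F_{N-n+i-\kappa_i})\ge i,\ \
i=1,\ldots,n\}
$$
has codimension $|\kappa|$, and we denote its class by $\sigma_\kappa$.

\begin{proposition}\label{pr}
Let $Y$ be an irreducible complex projective variety with morphisms
$\pi_1,\ldots,\pi_k:Y\to\Gr$. For a $k$-tuple
$x=(\kappa^1,\ldots,\kappa^k)$ of partitions in the rectangle, put
$$
c_Y(x):=\int_Y\pi_1^*\sigma_{\kappa^1}\cdots\pi_k^*\sigma_{\kappa^k}.
$$
Then $c_Y$ is Lorentzian on every box in $\Zset^{kn}$ all of whose
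integer points are such $k$-tuples.
\end{proposition}

\noindent{\bf Proof.} The main point is that adding a cell to a given
row is a hyperplane condition, as long as we stay within one horizontal
strip.

\medskip\noindent
{\bf Claim.} {\it Let $\alpha\le\beta$ be partitions in the rectangle
with $\beta_{i+1}\le\alpha_i$ for all $i<n$. There are an irreducible
projective variety $Z$, a birational morphism $\psi:Z\to X_\alpha$ and
nef classes $H_1,\ldots,H_n$ on $Z$ such that, for $m\in\Zset_+^n$, the
class $\psi_*(H^m)$ in $\Gr$ equals $\sigma_{\alpha+m}$ if
$m\le\beta-\alpha$, and is zero otherwise.}

\medskip\noindent
{\bf Proof.} Put $d_i:=N-n+i-\alpha_i$ and $l_i:=\beta_i-\alpha_i$. By
the assumption on $\alpha,\beta$, the intervals
$I_i:=\{d_i-l_i,\ldots,d_i\}$ are pairwise disjoint subsets of
$\{1,\ldots,N\}$. Let $X^\circ$ consist of the $V\in\Gr$ with
$$
\dim(V\cap F_{d_i})=i\quad\mbox{and}\quad
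\dim(V\cap F_{d_i-l_i-1})=i-1\qquad(i=1,\ldots,n).
$$
This is the union of the Schubert cells indexed by the partitions in
$[\alpha,\beta]$, and it is open and dense in $X_\alpha$. For
$V\in X^\circ$ the image of $V\cap F_{d_i}$ in
$F_{d_i}/F_{d_i-l_i-1}$ is a line. These lines define a morphism
$$
\tau:X^\circ\to P:=\Pset^{l_1}\times\cdots\times\Pset^{l_n}.
$$
Let $Z\subset\Gr\times P$ be the closure of its graph, let $\psi$ be the
first projection, and let $H_i$ be the hyperplane class of the $i$-th
factor of $P$. If some $m_i>l_i$, then $H^m=0$.

Suppose $m_i\le l_i$ for all $i$, and let $\Lambda\subset P$ be the
product of the linear subspaces $\Pset(F_{d_i-m_i}/F_{d_i-l_i-1})$. As a
set, $\tau^{-1}(\Lambda)=X^\circ\cap X_{\alpha+m}$, which is dense in
$X_{\alpha+m}$. Let $L$ be the product of the general linear groups of
the coordinate subspaces indexed by $I_1,\ldots,I_n$. It preserves
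$X^\circ$, commutes with $\tau$, and is transitive on $P$. By Kleiman's
theorem~\cite{Kl}, for general $g\in L$ the preimage of $g\Lambda$ in
$Z$ is generically reduced, has pure codimension $|m|$, and has no
component outside the graph of $\tau$. So it represents $H^m$, and
$\psi$ maps it birationally onto $gX_{\alpha+m}$. \qed

\medskip
Let $[a,b]$ be a box as in the proposition. Apply the Claim to each of
its $k$ factors and take the product. We obtain an irreducible variety
$Z$, a morphism $\psi:Z\to\Gr^k$ and nef classes $H_1,\ldots,H_{kn}$.
The class $\psi_*(H^m)$ is the product Schubert class indexed by $a+m$
if $m\le b-a$, and is zero otherwise.

Put $\pi:=(\pi_1,\ldots,\pi_k)$. The group $G:={\rm PGL}_N^k$ is
transitive on $\Gr^k$, and it is an open subset of
$E:=\Pset({\rm End}\,\Cset^N)^k$. The variety
$$
W^\circ:=\{(g,y,\zeta)\in G\times Y\times Z:\ \pi(y)=g\,\psi(\zeta)\}
$$
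is a fibre bundle over $Y\times Z$ whose fibres are cosets of a
parabolic subgroup. Hence it is irreducible. Let $W$ be its closure in
$E\times Y\times Z$. Take an ample class $\eta$ on $E$ and put
$h:=\dim E$.

For general $g\in G$, Kleiman's theorem shows that the fibre $W_g$
represents the intersection product of $Y$ and $gZ$ over $\Gr^k$. By
the projection formula,
$$
\int_W\eta^hH^m=\Bigl(\int_E\eta^h\Bigr)\int_{W_g}H^m
=\Bigl(\int_E\eta^h\Bigr)\int_Y\pi^*\psi_*(H^m).
$$
The last integral is $c_Y(a+m)$ for $m\le b-a$, and zero otherwise. The
proposition now follows from (L1). \qed

\medskip
To obtain Theorem~\ref{t2}, choose an integer $t$ such that all entries
of the points of the given box lie in $[-t,t]$, and let $N:=n+3t$.
Adding $t$ to every entry turns $\lambda,\mu,\nu$ into partitions in
the rectangle. The integral over $\Gr$ of the product of the three
Schubert classes is the multiplicity of $\det^{3t}$ in the
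corresponding tensor product, that is, $c(\lambda,\mu,\nu)$. So we may
apply Proposition~\ref{pr} with $Y=\Gr$ and three identity maps.

For Theorem~\ref{t1} we may assume that $p\ne q$ and that $x+d$ and
$x-d$ lie in $\Cscr$. Then the whole box $[x-e_p-e_q,\,x+e_p+e_q]$ lies
in $\Cscr$. Indeed, each gap attains its minimum over this box at one
of the points $x\pm d$. By Theorem~\ref{t2}, the nonnegative matrix
$$
\begin{pmatrix}c(x+d)&c(x)\\ c(x)&c(x-d)\end{pmatrix}
$$
has at most one positive eigenvalue. Hence its determinant is at most
zero. \qed

\medskip
It remains to deduce Corollary~\ref{cor}. We will use the following
observation here and in the next section.

\begin{itemize}
\item[(S)] Let a symmetric matrix $(A_{pq})_{p,q\ge0}$ have at most one
positive eigenvalue, and let $A_{00}>0$. Then the matrix with entries
$A_{0p}A_{0q}-A_{00}A_{pq}$ ($p,q\ge1$) is positive semidefinite.
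\end{itemize}
This holds because the Schur complement of $A_{00}$ has no positive
eigenvalue. If $A$ is nonnegative, the diagonal entries of the matrix
in (S) are at most $A_{0p}^2$. So its $(p,q)$ entry is at least
$-A_{0p}A_{0q}$, which gives $A_{00}A_{pq}\le2A_{0p}A_{0q}$. This proves
part (i). For part (ii), observe that for every $w$
$$
\sum_{y\in[a,b]}c(y)e^{-\langle w,y-x\rangle}
\ge\prod_i\bigl(c(x^i)e^{-\langle w,x^i-x\rangle}\bigr)^{t_i}
=\prod_ic(x^i)^{t_i},
$$
and apply (L3). \qed

\section{Proof of Theorem~\ref{t3}}\label{s3}

The plan is as follows. We replace $\log c$ by a regularized function
$\varphi$ whose matrix of second differences is negative semidefinite
away from the walls. Averaging $\varphi$ over Poisson variables turns
these second differences into true second derivatives, with no error
term. The Poisson variables deviate by about $\sqrt T$ from their
means, which explains the condition on the gaps.

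We may assume that all $t_i>0$ and all $c(x^i)>0$. Let $s:=3n$, and let
$\Omega$ be the convex hull of the points $x^i$. Put
$$
r:=\bigl\lceil A\sqrt{T\log M}\,\bigr\rceil,\qquad R:=r+9,
$$
where $A\ge5$ is an absolute constant to be fixed at the end. The
constants hidden in $O(\cdot)$ below do not depend on $A$. We take $C$
so large that all gaps on $\Omega$ are at least $2(r+R+2)$. Since a gap
is at most $2M$, we have $r+R+2\le M$ and $n\le M$.

Consequently, a box whose points are within distance $r+R+2$ of one
point of $\Omega$ lies in $\Cscr$. (Distances are taken in the norm
$\|\cdot\|$.) For an integer point $y$ of such a box, Weyl's dimension
formula gives $c(y)\le(4M+1)^{n(n-1)/2}$. Therefore
\begin{equation}\label{eq:size}
0\le\log c(y)\le M^3\qquad\mbox{whenever } c(y)>0 .
\end{equation}

\medskip
{\em Step 1: every $z\in\Omega$ is within distance $7$ of an integer
point $y$ with $c(y)>0$.}

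By the theorems of Klyachko and Knutson--Tao (see~\cite{Fu}), an
integer triple $y=(\lambda,\mu,\nu)\in\Cscr$ with $|y|=0$ has $c(y)>0$
if and only if it satisfies Horn's inequalities
\begin{equation}\label{eq:horn}
\lambda(I)+\mu(J)+\nu(K)\le0 .
\end{equation}
Here $\lambda(I):=\sum_{i\in I}\lambda_i$, and $(I,J,K)$ runs over a
certain family of triples of $k$-element subsets of $\{1,\ldots,n\}$,
$0<k<n$. We only need to know that the elements of $I,J,K$ always add
up to $2k(n-k)+3k(k+1)/2$.

All points of $\Omega$ satisfy~(\ref{eq:horn}); in particular,
$c(x)>0$. Let $\rho_i:=(n+1)/2-i$. On the triple $(\rho,\rho,\rho)$ the
left side of~(\ref{eq:horn}) equals $-k(n-k)/2$. Hence on
$$
z':=z+\frac{12}{n}(\rho,\rho,\rho)
$$
it is at most $-6k(n-k)/n\le-3\min\{k,n-k\}$. Round the entries of $z'$
up or down to get an integer vector $y$ with $|y|=0$. This changes the
left side of~(\ref{eq:horn}) by at most $3k$. Passing to the
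complementary sets, we see that the change is also at most $3(n-k)$. So
$y$ satisfies~(\ref{eq:horn}). Finally, $\|y-z\|\le7$ and $y\in\Cscr$.

\medskip
{\em Step 2: a supporting slope at $x$.}

Let $S$ be the support of $c$ in the box of radius $r+R$ centred at
$x$. It is M-convex by Theorem~\ref{t2}. Put
$$
D:=\log c(x)+s\log\bigl(e(r+R+1)\bigr)+1 .
$$
By (L3), there is $w\in\Rset^s$ such that
\begin{equation}\label{eq:slope}
\log c(y)\le D+\langle w,y-x\rangle\qquad\mbox{for all }y\in S.
\end{equation}
We show that $w$ can be chosen with $\|w\|\le M^{O(1)}$. (General
bounds of this kind are given in~\cite{SV}.)

Since $|y-x|=0$ on $S$, we may shift $w$ by a constant vector and write
it as $\sum_U\gamma_U{\bf1}_U$. Here $U$ runs over a chain of fewer than
$s$ subsets of coordinates, and all $\gamma_U>0$. We assert that
\begin{equation}\label{eq:tight}
\gamma_U>D\quad\mbox{implies}\quad(y-x)(U)\ge0\ \mbox{ for all }y\in S .
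\end{equation}
Suppose not. A point of an M-convex set minimizes a linear function
whenever no single exchange decreases it~\cite[Theorem~6.26]{Mu}. So
there are $p\in U$ and $q\notin U$ with $x-e_p+e_q\in S$. At this point
the right side of~(\ref{eq:slope}) is at most $D-\gamma_U<0$, contrary
to~(\ref{eq:size}).

Now put $\Gamma:=M^3+s^2MD$ and replace each $\gamma_U>\Gamma$ by
$\Gamma$. Consider $y\in S$. If $(y-x)(U)=0$ for all the altered sets
$U$, then~(\ref{eq:slope}) is unchanged. Otherwise,
by~(\ref{eq:tight}), the sets with $\gamma_U>D$ contribute at least
$\Gamma$ to the new value of $\langle w,y-x\rangle$, while the other
sets contribute at least $-s^2MD$. Then~(\ref{eq:slope}) follows
from~(\ref{eq:size}). The new $w$ has $\|w\|\le s\Gamma\le M^{O(1)}$.

\medskip
{\em Step 3: the regularized function.}

Put $c_w(y):=c(y)e^{-\langle w,y-x\rangle}$. For $u\in\Zset^s$ within
distance $r+2$ of $\Omega$, define
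$$
\varphi(u):=\log\sum_{\|y-u\|\le R}c_w(y).
$$
The sum is positive by Step 1. For all other $u\in\Zset^s$ put
$\varphi(u):=0$. Note that $u$ is not required to satisfy $|u|=0$.
By~(\ref{eq:size}) and Step 2, there is a number $B\le M^{O(1)}$ that
bounds the absolute values of $\varphi$ and of all $\log c_w(x^i)$. Let
$\Delta_p\varphi(u):=\varphi(u+e_p)-\varphi(u)$.

\medskip\noindent
{\bf Claim.} {\it If $u\in\Zset^s$ is within distance $r$ of $\Omega$,
then the matrix $(\Delta_p\Delta_q\varphi(u))_{p,q}$ is negative
semidefinite.}

\medskip\noindent
{\bf Proof.} Let ${\bf1}$ be the all-ones vector, and consider the
polynomial in $z_0,z_1,\ldots,z_s$
$$
\Bigl(\sum_y c_w(y)\,z^{\,y-u+R{\bf1}}\Bigr)\,
\prod_{p=1}^s\ \sum_{i=0}^{2R}z_p^iz_0^{2R-i},
$$
where $y$ runs over the box $[u-R{\bf1},\,u+(R+2){\bf1}]\subset\Cscr$,
and the monomials $z^m$ involve $z_1,\ldots,z_s$ only. This polynomial
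is homogeneous, and its coefficient array is Lorentzian by
Theorem~\ref{t2} and (L2).

For $v\in\Zset_+^s$ with $|v|\le2$, the coefficient of $z^{2R{\bf1}+v}$
times the appropriate power of $z_0$ equals $e^{\varphi(u+v)}$. Hence
the matrix with positive entries
$$
A_{00}=e^{\varphi(u)},\qquad A_{0p}=A_{p0}=e^{\varphi(u+e_p)},\qquad
A_{pq}=e^{\varphi(u+e_p+e_q)}
$$
has at most one positive eigenvalue. By (S), the matrix
$$
Q_{pq}:=1-\frac{A_{00}A_{pq}}{A_{0p}A_{0q}}
=1-e^{\Delta_p\Delta_q\varphi(u)}
$$
is positive semidefinite. Its diagonal entries are less than $1$, so
all its entries are less than $1$ in absolute value. Therefore
$$
\Delta_p\Delta_q\varphi(u)=\log(1-Q_{pq})=-\sum_{j\ge1}Q_{pq}^{\,j}/j .
$$
Entrywise powers of a positive semidefinite matrix are positive
semidefinite, and the Claim follows. (This passage to logarithms is
classical; cf.~\cite{Bap}.) \qed

\medskip
{\em Step 4: Poisson averaging.}

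For $z\in\Omega$, let $X(z)\in\Zset^s$ be the random vector with
independent coordinates such that $X_p(z)-x_p+2T$ is a Poisson variable
with mean $z_p-x_p+2T$. These means lie in $[T,3T]$, and
$\Eset X(z)=z$. The same definition makes sense in a neighbourhood of
$\Omega$ in $\Rset^s$. Put
$$
F(z):=\Eset\,\varphi(X(z)).
$$
Differentiating a Poisson expectation with respect to the mean replaces
the function by its forward difference. So
\begin{equation}\label{eq:hess}
\partial_p\partial_qF(z)=\Eset\,\Delta_p\Delta_q\varphi(X(z))
\qquad\mbox{for all }p,q .
\end{equation}

By the Chernoff bound, the probability that $\|X(z)-z\|>r$ is at most
$$
2s\exp\Bigl(-\frac{r^2}{2(3T+r)}\Bigr)\le\delta:=2sM^{-A/4}.
$$
Here we used $A^2T\log M\le r^2$, $r\le AT+1$ and $A\ge5$. When
$\|X(z)-z\|\le r$, the Claim applies to $X(z)$. In the opposite case,
the matrix of second differences has entries at most $4B$ in absolute
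value. Thus~(\ref{eq:hess}) shows that on $\Omega$ all eigenvalues of
the Hessian of $F$ are at most $4sB\delta$. The Euclidean distance from
$x$ to each $x^i$ is at most $2M\sqrt s$, so
\begin{equation}\label{eq:conc}
F(x)\ge\sum_it_iF(x^i)-8s^2M^2B\delta .
\end{equation}

If $\|X(x^i)-x^i\|\le r$, then the sum defining $\varphi(X(x^i))$
contains the term $c_w(x^i)$. Hence
$F(x^i)\ge\log c_w(x^i)-2B\delta$. The linear terms cancel in the convex
combination, and we get
\begin{equation}\label{eq:ends}
\sum_it_iF(x^i)\ge\sum_it_i\log c(x^i)-2B\delta .
\end{equation}

If $\|X(x)-x\|\le r$, then every nonzero term in the sum defining
$\varphi(X(x))$ comes from a point of $S$, and is at most $e^D$
by~(\ref{eq:slope}). Hence
\begin{equation}\label{eq:mid}
F(x)\le D+s\log(2R+1)+B\delta=\log c(x)+O(n\log M)+B\delta .
\end{equation}

Since $s$ and $B$ are at most $M^{O(1)}$, we can fix $A$ so that the
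terms containing $\delta$ in~(\ref{eq:conc})--(\ref{eq:mid}) add up to
at most $1$. These three inequalities then give
$$
\log c(x)\ge\sum_it_i\log c(x^i)-O(n\log M).
$$
Enlarging $C$ if necessary, we obtain Theorem~\ref{t3}. \qed

\section{Proof of Theorem~\ref{t4}}\label{s4}

For positive integers $a,b$, let $(b^a)$ be the rectangle with $a$ rows
and $b$ columns. Denote by $I(a,b)$ the coefficient of the Schur
function $s_\mu$, where $\mu=((16b)^{2a})$, in $s_{(b^a)}^{32}$.

This power is the skew Schur function of $32$ rectangles placed corner
to corner. Thus $I(a,b)=c_{\lambda\mu}^\nu$, where $\nu$ has the parts
$32b,31b,\ldots,b$ and $\lambda$ has the parts $31b,30b,\ldots,0$, each
repeated $a$ times. For fixed $a$, the triple $(\lambda,\mu,\nu^*)$ is
proportional to $b$, and it makes sense for every $n\ge32a$.

We use the dimension formula for a rectangular module of $\GL_{k+l}$:
\begin{equation}\label{eq:dim}
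\dim V_{(h^k)}=\prod_{i=1}^k\prod_{j=1}^l\Bigl(1+\frac h{i+j-1}\Bigr).
\end{equation}

{\em A lower bound.} Let $V:=V_{(b^a)}$ for $\GL_{2a}$. Since
$V^*\cong V\otimes\det^{-b}$, we have $I(a,b)=\sum_\kappa m_\kappa^2$,
where $m_\kappa$ is the multiplicity of $V_\kappa$ in $V^{\otimes16}$.
In particular, $I(a,b)\ge1$.

Now let $b=a$. By~(\ref{eq:dim}), $\dim V\ge(3/2)^{a^2}$. By the Cauchy
identity,
$$
\sum_{|\kappa|=16a^2}(\dim V_\kappa)^2
=\dim{\rm Sym}^{16a^2}(\Cset^{2a}\otimes\Cset^{2a})
\le\binom{20a^2}{4a^2}\le(5e)^{4a^2}.
$$
Applying the Cauchy--Schwarz inequality to
$(\dim V)^{16}=\sum m_\kappa\dim V_\kappa$, we obtain
\begin{equation}\label{eq:low}
\log I(a,a)\ge\bigl(32\log\tfrac32-4\log(5e)\bigr)a^2\ge2a^2 .
\end{equation}

{\em An upper bound.} Let $K:=2^{13}$ and $a=Kb$. Conjugating all the
partitions, we see that $I(a,b)$ is the multiplicity of $\det^{2a}$ in
the $32$nd tensor power of the $\GL_{16b}$-module $V_{(a^b)}$.
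By~(\ref{eq:dim}), this module has dimension at most
$\binom{a+b}{b}^{15b}\le(2eK)^{15b^2}$. Hence
\begin{equation}\label{eq:up}
\log I(a,b)\le480\,b^2\log(2eK)\le Kb^2=a^2/K .
\end{equation}

From~(\ref{eq:low}) and~(\ref{eq:up}),
$$
\sum_{i=0}^{12}2^{12-i}\bigl(\log I(a,2^{i+1}b)-2\log I(a,2^ib)\bigr)
=\log I(a,a)-K\log I(a,b)\ge a^2 .
$$
The coefficients $2^{12-i}$ add up to less than $K$. So for some $i$ we
have
$$
I(a,2^{i+1}b)\ge e^{a^2/K}I(a,2^ib)^2 .
$$
Given a large $n$, take the largest multiple $a$ of $K$ with $32a\le n$,
and let $x$ be the triple corresponding to $I(a,2^ib)$. Then
$\|2x\|\le32a\le n$ and $a\ge n/64$. The theorem follows with
$\gamma=2^{-25}$. \qed

\section{Concluding Remarks}\label{s5}

Proposition~\ref{pr} is not restricted to three factors or to $Y=\Gr$.
We describe some other cases in parts A--C.

\medskip
{\bf A.} In the notation of~\cite{DKK}, the skew Kostka number
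$K(\lambda\setminus\bar\lambda,\nu)$ counts the integer strip-concave
arrays on a trapezoid with the given boundary. In a large Grassmannian
it equals
$$
\int_\Gr\sigma_{\lambda^\vee}\,\sigma_{\bar\lambda}\,
\prod_i\sigma_{(\nu_i)},
$$
where $\lambda^\vee$ is the complement of $\lambda$ in the rectangle.
Each $\nu_i$ is a separate one-row partition, so no order is imposed on
the content. By Proposition~\ref{pr}, this number is Lorentzian jointly
in $(\lambda^\vee,\bar\lambda,\nu)$ on every box on which $\lambda^\vee$
and $\bar\lambda$ remain partitions and $\nu$ remains nonnegative.

Varying only $\nu$, with $\bar\lambda=0$, we recover the theorem
of~\cite{HMMS}. We also get log-concavity along root directions in
either shape, and along the directions that change a shape and the
content together.

\medskip
{\bf B.} The space of stable maps of genus $0$ and degree $d$ to $\Gr$
with three marked points is an irreducible projective
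variety~\cite{KP}. Apply Proposition~\ref{pr} to its evaluation maps.
We find that, for fixed $d$, the Gromov--Witten invariants
$\langle\sigma_\lambda,\sigma_\mu,\sigma_\nu\rangle_d$ are Lorentzian on
every box consisting of partitions in the rectangle. In particular,
quantum Littlewood--Richardson coefficients are log-concave along root
directions.

\medskip
{\bf C.} Conjugating the three partitions does not change
$c_{\lambda\mu}^\nu$. So Theorems~\ref{t1} and~\ref{t2} also hold with
column lengths as coordinates, and with vertical strips in place of
horizontal ones. The triples in Section~\ref{s4} escape both versions.
Passing from $0$ to $2x$ adds whole rectangles, and these are neither
horizontal nor vertical strips.

\medskip
{\bf D.} Two questions are left open. First, we do not know
whether~(\ref{eq:ok}) holds exactly, without the factor in
Corollary~\ref{cor}(ii), whenever $x+d$ and $x-d$ lie in a common box
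inside $\Cscr$.

Second, Theorems~\ref{t3} and~\ref{t4} do not locate the threshold for
the gaps. The former needs gaps of order $\sqrt{T\log M}$, while the
triples in the latter have many zero gaps. We do not know whether an
error $M^{O(n)}$ suffices for all triples with positive gaps.

\end{document}
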